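# The dimensions of Liouville quantum gravity and of its geodesics at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotics of the Hausdorff dimension of $\gamma$-Liouville quantum gravity as $\gamma\to0$. We prove that $d_\gamma=2+(c_*+o(1))\gamma^{4/3}$ and identify $c_*>0$ through a variational problem for curves in a Brownian potential. This disproves the Ding–Gwynne formula $d_\gamma=2+\gamma^2/2+\gamma/\sqrt6$. We also prove that every geodesic has Euclidean dimension $1+(c_*/6+o(1))\gamma^{4/3}$.

## 1. Introduction

Let $h$ be the whole-plane Gaussian free field (GFF) with zero average on the unit circle. Let $h^*_\varepsilon$ be its convolution with the heat kernel at time $\varepsilon^2/2$. Liouville first passage percolation (LFPP) with parameter $\xi>0$ gives a path $P$ the length $\int_Pe^{\xi h^*_\varepsilon}ds$. Let $\mathfrak a_\varepsilon$ be the median of the least length of a left-right crossing of $[0,1]^2$. By [DG2, Proposition 1.1],
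$$\mathfrak a_\varepsilon=\varepsilon^{\lambda(\xi)+o(1)},\qquad \lambda(\xi)=1-\xi Q(\xi).\tag{1}$$

For $\gamma\in(0,2)$ and $\xi=\gamma/d_\gamma$, rescaled LFPP converges to the Liouville quantum gravity (LQG) metric $D_h$ [DDDF, GM1]. Here $d_\gamma>2$ is the Hausdorff dimension of $(\mathbb C,D_h)$, and $Q=2/\gamma+\gamma/2$ [DG1, GP2]. Thus
$$d_\gamma=\frac{2+\gamma^2/2}{1-\lambda(\xi)}.\tag{2}$$

The function $Q(\xi)$ governs the whole theory, including the critical point $Q=2$ studied in [DG3]. It is defined by subadditivity, and determining it is a central open problem (see [DDG]). The only known value of the dimension is $d_{\sqrt{8/3}}=4$.

### Previous results

For small $\gamma$, the best known bounds were
$$c\,\frac{\gamma^{4/3}}{\log(1/\gamma)}\le d_\gamma-2\le\sqrt2\,\gamma+\frac{\gamma^2}2 .$$
The lower bound is due to Ding and Goswami [DGo] and refuted Watabiki's prediction. The upper bound is in [DG1]. The later improvements [GP1, CC] do not affect this regime.

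Ding and Gwynne [DG1] proposed the formula $d_\gamma=2+\gamma^2/2+\gamma/\sqrt6$. It was consistent with all known bounds on $(0,2)$, and it fits simulations well away from $\gamma=0$ [BB].

The Euclidean dimension of geodesics was known to be greater than $1$ [FG] and at most $1+O(\gamma)$ [GP2].

### New results

Let $\zeta$ be a white noise on $\mathbb R^2$. For $f:[0,1]\to\mathbb R$ put
$$W(f)=\int_0^1\!\!\int_0^{f(s)}\zeta(s,v)\,dv\,ds,\qquad \mathcal E(f)=\frac12\int_0^1f'(s)^2ds.$$
Let $\mathcal P_N$ be the space of continuous $f$ that vanish at $0$ and $1$ and are affine on each interval $[j/N,(j+1)/N]$. Set $A_N=\max_{\mathcal P_N}(W-\mathcal E)$. We use the following theorem, rescaled to the unit interval. It sharpens work of Otto, Palmieri and Wagner [OPW].

**Theorem A** (Otto–Palmieri [OP, Theorem 1]). *There are $a^*,C\in(0,\infty)$ such that, for every power of two $N$,*
$$\mathbb E\exp\big[(|A_N-a^*\log N|/C)^{3/2}\big]\le e.$$

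Put $\kappa=(2\pi)^{2/3}a^*$ and $c_*=(2\pi^2)^{1/3}a^*$.

**Theorem 1.** *As $\xi\to0$ and $\gamma\to0$, respectively,*
$$1-\xi Q(\xi)=\kappa\,\xi^{4/3}+O(\xi^{4/3+1/18}),\qquad d_\gamma=2+c_*\gamma^{4/3}+O(\gamma^{4/3+1/18}).$$

**Theorem 2.** *There is a constant $C$ such that the following holds for every sufficiently small $\gamma$. Almost surely, for every $D_h$-geodesic between distinct points, both its Euclidean Hausdorff dimension and its upper Minkowski dimension are within $C\gamma^{4/3+1/36}$ of*
$$1+\frac{c_*}6\gamma^{4/3}.$$

Theorem 1 rules out the Ding–Gwynne formula, and every other formula for $d_\gamma$ that is $C^2$ at $\gamma=0$. We know no closed form for $a^*$. However, it cancels in the following consequence of the two theorems:
$$\lim_{\gamma\to0}\frac{\dim(\text{geodesic})-1}{d_\gamma-2}=\frac16.$$

### Method

Along nearly horizontal curves, the vertical derivative of $h$ acts as $\sqrt{2\pi}$ times a white noise. We group scales into blocks of logarithmic length about $\xi^{-1/2}$. A block is short enough to linearize $e^{\xi h}$. It is also long enough for the optimal gain to be nearly deterministic, simultaneously for all segments. This lets us iterate over blocks for arbitrary paths (Sections 3 and 4).

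For Theorem 2 we prove a concentration estimate for $D_h$. It forces geodesics to be nearly optimal within most blocks (Sections 5 and 6).

The exponent $4/3$ and the scale-by-scale construction of short paths go back to [DGo]. Cheng, Otto and Palmieri [COP] used polygonal coarse-graining to reduce a white-noise isoperimetric problem to Theorem A. The self-bounding argument in Section 5 is in the spirit of the Efron–Stein argument of [DDDF].

## 2. Setup

Constants $C,c>0$ are universal and may change from line to line. The parameter $\xi$ is always sufficiently small. We write $|P|$ for Euclidean length and $\ell_\phi(P)=\int_Pe^{\xi\phi}ds$. Let $B=\overline{B(0,20)}$.

**Parameters.** Let $\delta=\xi^{1/18}$. Choose powers of two $M$ and $R$ with
$$T:=\log M\in[\delta^{-9},\delta^{-9}+1],\qquad R\in[\xi^{-4},2\xi^{-4}].$$
Then $R^2\le M$. Put $r_k=M^{-k}$ and
$$m=\kappa\xi^{4/3}T\asymp\delta^{15},\qquad\omega=\delta m\asymp\delta^{16},\qquad t=T/\omega\asymp\delta^{-25}.$$
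The gain in one block will be $m$, with an error of order $\omega$.

Call a random variable $X\ge0$ **small** if $\mathbb Ee^{tX/C}\le e^{CT}$ for a universal $C$. After a change of $C$, this is equivalent to
$$\mathbb P(X>Cu\omega)\le e^{-uT}\quad\text{for all }u\ge1.$$
Smallness is preserved by sums of boundedly many variables, by maxima of $e^{CT}$ variables, and by conditional expectations. The absolute value of a centered Gaussian variable of variance at most $C\omega^2/T\asymp\delta^{41}$ is small.

**Frequency bands.** For a compactly supported signed measure $\nu$ of total mass zero and finite energy,
$$\operatorname{Var}\langle h,\nu\rangle=-\iint\log|z-w|\,d\nu\,d\nu=\frac1{2\pi}\int\frac{|\hat\nu(p)|^2}{|p|^2}\,dp.\tag{3}$$
Let $h_{(a,b]}$ be the part of $h$ with frequencies $a<|p|\le b$. It is a smooth, stationary, isotropic field of variance $\log(b/a)$. Disjoint bands are independent. The field $h_{\le b}=h-h_{(b,\infty)}$ is smooth.

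Suppose that a stationary centered Gaussian field $\phi$ has variance at most $v$ and gradient variance at most $vK^2$, with $K\ge2$. Dudley's bound and the Borell–TIS inequality give
$$\mathbb P\Big(\sup_B|\phi|>C\sqrt{v(\log K+s)}\Big)\le e^{-s}\qquad(s\ge0).\tag{4}$$

Set $\psi=h_{(1/R,RM]}$ and $\psi^-=h_{(1/R,R]}$, and define
$$H=\sup_B\Big(|\psi|+|\psi^-|+\frac{|\nabla\psi|+|\nabla\psi^-|}{RM}+\frac RM|\nabla h_{(1/R,M/R]}|\Big).$$
By (4), $\mathbb P(H>CT\sqrt u)\le e^{-uT}$ for $u\ge1$. Since $\xi T\asymp\delta^9$,
$$(\xi H/\delta)^2\text{ and }\xi H/R\text{ are small.}\tag{5}$$

**Segments.** A segment $e=[x,y]$ is **standard** if $|x|\le10$ and $1\le|e|\le2$. Fix a net of at most $e^{CT}$ standard segments that approximates both endpoints of every standard segment to within $M^{-2}$.

For a fixed standard $e$ and any $b\in(R,\infty]$,
$$\operatorname{Var}\big(\text{average of }h_{(R,b]}\text{ over }e\big)\le C/R.\tag{6}$$
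Indeed, take $e$ horizontal. The variance is at most $C\int(1+p_1^2)^{-1}dp_1\int\max(R,|p_2|)^{-2}dp_2$.

## 3. One block of scales

### 3.1 The linear problem

For a standard $e=[x,y]$, let $V_e(w)=\xi\psi(x+(y-x)w)$. Define $V_e^-$ in the same way from $\psi^-$. Put
$$G_e(f)=\int_0^1\big[V_e(s)-V_e(s+if(s))\big]ds,\qquad\mathcal K=\{f\in\mathcal P_M:\mathcal E(f)\le4m\},$$
$$F_\mu(e)=\max_{f\in\mathcal P_{R^2M},\ |f|\le1}(G_e-\mu\mathcal E)(f),\qquad F(e)=\max_{\mathcal K}(G_e-\mathcal E).$$
For $f\in\mathcal K$ we have $\sup|f|\le\int|f'|\le C\sqrt m$.

**Lemma 3.** *For each fixed $\mu\in[1/2,2]$, the suprema over standard $e$ of the following quantities are small:*
$$(F_\mu(e)-\mu^{-1/3}m)_+,\qquad(m-F(e))_+,\qquad\Big|\int_0^1(V_e-V_e^-)(s)\,ds\Big|.$$

*Proof.* Moving $e$ to a nearby net segment changes $V_e$ and $V_e^-$ by at most $C\xi HR/M\le C\xi H/R$ on $[0,1]\times[-1,1]$. By (5), it suffices to treat a fixed $e$. The third quantity is then small by (6).

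*Coupling to white noise.* The field $\phi=V_e/\xi$ has the law of $h_{(a,b]}$ with $a=|e|/R$ and $b=|e|RM$. Let $\tilde\phi$ be an independent copy. Let $\zeta_{\rm lo}$ and $\zeta_{\rm hi}$ be the parts of an independent white noise with $|p|\le a$ and $|p|>b$. Then
$$\zeta=(2\pi)^{-1/2}(-\partial_2\phi+\partial_1\tilde\phi)+\zeta_{\rm lo}+\zeta_{\rm hi}$$
has constant spectral density $(2\pi)^{-2}$, so it is a white noise.

Let $\sigma=\sqrt{2\pi}\,\xi$, so that $\sigma^{4/3}a^*T=m$. Integrating under the graph of $f$ and using $f(0)=f(1)=0$ gives
$$\sigma W(f)=G_e(f)-\xi\int_0^1\tilde\phi(s+if(s))f'(s)\,ds+\sigma W_{\rm lo}(f)+\sigma W_{\rm hi}(f).\tag{7}$$
Rescaling the vertical axis shows that
$$\max_{\mathcal P_N}(\sigma W-\mu\mathcal E)\overset d=\sigma^{4/3}\mu^{-1/3}A_N.\tag{8}$$

*The first quantity.* By (7), $G_e(f)=\mathbb E[\sigma W(f)\mid\phi]$. So $F_\mu(e)$ is at most the conditional expectation of the maximum in (8), with $N=R^2M$. By Jensen's inequality and Theorem A, with probability at least $1-e^{-uT}$,
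$$F_\mu(e)\le\sigma^{4/3}\mu^{-1/3}\big(a^*\log(R^2M)+C(uT)^{2/3}\big).$$
This suffices, because $\log R+T^{2/3}\le\delta T$.

*The second quantity.* If $\mathcal E(f)>4m$, then $(\sigma W-\mathcal E)(f)\le(\sigma W-\mathcal E/2)(f)-2m$. Since $0\in\mathcal K$,
$$\max_{\mathcal P_M}(\sigma W-\mathcal E)\le\max_{\mathcal K}(\sigma W-\mathcal E)+\Big(\max_{\mathcal P_M}(\sigma W-\mathcal E/2)-2m\Big)_+.$$
As $2^{1/3}<2$, Theorem A and (8) give $\mathbb E\max_{\mathcal K}(\sigma W-\mathcal E)\ge m-C\xi^{4/3}$.

We now bound the expected suprema over $\mathcal K$ of the last three terms in (7).

- The first is at most $C\xi T\sqrt m\le\omega$, by (4).
- The second is at most $C\xi/R\le\omega$, also by (4).
- For the third, let $g$ be the signed indicator of the region under $f$. It satisfies $\|g(\cdot+v)-g\|_2^2\le C|v|$. Averaging over $|v|\le1/b$ and applying Plancherel's theorem gives $\operatorname{Var}W_{\rm hi}(f)\le C/(RM)$. Also $\operatorname{Var}(W_{\rm hi}(f_1)-W_{\rm hi}(f_2))\le\|f_1-f_2\|_\infty$, and $\mathcal P_M$ has dimension less than $M$. Dudley's bound therefore gives
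$$\sigma\,\mathbb E\sup_{\mathcal K}W_{\rm hi}\le C\xi\int_0^{C(RM)^{-1/2}}\!\sqrt{M\log(C/s)}\,ds\le C\xi\sqrt{T/R}\le\omega.$$

Hence $\mathbb EF(e)\ge m-C\omega$. For $f\in\mathcal K$ we have $\operatorname{Var}G_e(f)\le\sigma^2\int|f|\le C\xi^2\sqrt m\le\delta^{41}$. By Gaussian concentration, $|F(e)-\mathbb EF(e)|$ is small. ∎

### 3.2 From paths to graphs

The following Lipschitz truncation handles overhangs and steep parts of a path.

**Lemma 4.** *Let $P$ be a path from $0$ to $1$ of length $1+E$. There is a $1$-Lipschitz function $f$ with $f(0)=f(1)=0$ and $(1-\delta)\mathcal E(f)\le E$ such that, for every continuous $V$,*
$$\Big|\int_PV\,ds-\int_0^1V(s+if(s))\,ds\Big|\le\frac{5E}\delta\sup|V|.$$
*The supremum is taken over $P$ and the graph of $f$.*

*Proof.* Parametrize $P$ by arclength on $[0,1+E]$. The function $b(s)=s-\operatorname{Re}P(s)$ is nondecreasing from $0$ to $E$. Let $J$ be the closed set of $s$ such that $|b(s')-b(s)|\le\delta|s'-s|$ for all $s'$. By the one-dimensional maximal inequality, the complement of $J$ has measure at most $2E/\delta$.

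If $s<s'$ and one of them lies in $J$, then
$$\operatorname{Re}(P(s')-P(s))\ge(1-\delta)(s'-s)\ge(1-\delta)|P(s')-P(s)|.$$
Replace $P$ by its chord on each complementary interval of $J\cup\{0,1+E\}$. The result is the graph of a function $f$ with $\sqrt{1+f'^2}\le(1-\delta)^{-1}$. The length has not increased, so
$$E\ge\int_0^1\frac{f'^2}{1+\sqrt{1+f'^2}}\ge(1-\delta)\mathcal E(f).$$

Consider the image under $P$ of the measure $\mathbf 1_J(1-b')\,ds$. It is dominated by arclength on $P$, which has mass $1+E$. It is also dominated by horizontal length on the graph of $f$, which has mass $1$. Its own mass is at least $1-2E/\delta$. So the two dominating measures differ by at most $E+4E/\delta$ in total variation norm. ∎

### 3.3 The nonlinear problem

**Proposition 5.** *There is a small variable $\Delta\ge\omega+(\xi H/\delta)^2+\xi H/R$, determined by the frequencies in $(1/R,RM]$, such that the following holds for every standard segment $e$.*

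*(a) Every rectifiable path $P\subset B$ with the same endpoints as $e$ satisfies*
$$\log\frac{\ell_\psi(P)}{\ell_{\psi^-}(e)}\ge-m+\frac{\sqrt\delta}2\Big|\log\frac{|P|}{|e|}-\frac m3\Big|-C\Delta.$$

*(b) There is a polygonal path $P$ with the same endpoints as $e$, lying within distance $1/10$ of $e$ and with edge lengths in $[1/M,2/M]$, such that*
$$\log\frac{\ell_\psi(P)}{\ell_{\psi^-}(e)}\le-m+C\Delta.$$

*Proof.* For $\theta=\pm\sqrt\delta$, put $\mu_\theta=(1-5\delta-\theta)(1-\delta)$. Let $\Delta$ be the sum of $\omega$, the variables in (5), and the suprema in Lemma 3 for these two values of $\mu$.

Any segment of length at least $1/M$ can be divided into pieces with lengths in $[1/M,2/M]$. If $\Delta\ge\delta^2$, then $\xi H\le\delta\sqrt\Delta\le\Delta$ and $m\le\Delta$. In that case (a) is immediate, and (b) holds for a subdivision of $e$.

Assume now that $\Delta<\delta^2$. Then $\xi H\le\delta^2$ and $(\xi H)^2\le\Delta$. Writing $I=\int_0^1V_e(s)\,ds$, we have
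$$\ell_{\psi^-}(e)/|e|=1+I+O(\Delta)=1+O(\delta^2).\tag{9}$$

(a) Map $e$ to $[0,1]$ and apply Lemma 4, with $1+E=|P|/|e|$. Using $e^V\ge1+V$, we get
$$\frac{\ell_\psi(P)}{|e|}\ge1+(1-5\delta)E+I-G_e(f)\ge1+I+\theta E-(G_e-\mu_\theta\mathcal E)(f).$$
Replace $f$ by its interpolant in $\mathcal P_{R^2M}$. This does not increase $\mathcal E$, and it changes $G_e$ by at most $C\xi H/R$. Hence
$$(G_e-\mu_\theta\mathcal E)(f)\le\mu_\theta^{-1/3}m+C\Delta\le m+\theta m/3+C\Delta.$$
Choose $\theta$ to have the sign of $E-m/3$ and divide by (9). This gives
$$\frac{\ell_\psi(P)}{\ell_{\psi^-}(e)}\ge(1-m-C\Delta)\Big(1+\frac{\sqrt\delta}2\Big|E-\frac m3\Big|\Big).$$
By concavity, the logarithm of the last factor is at least
$$\frac{\sqrt\delta}2\log(1+|E-m/3|)\ge\frac{\sqrt\delta}2\,|\log(1+E)-\log(1+m/3)|.$$
Since $m^2\le\Delta$, part (a) follows.

(b) Let $f\in\mathcal K$ attain $F(e)$. Let $P$ be the image of its graph under $w\mapsto x+(y-x)w$, with edges subdivided as needed. Then
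$$\frac{\ell_\psi(P)}{|e|}\le\int_0^1e^{V_e(s+if(s))}ds+e^{\delta^2}\mathcal E(f)\le1+I-F(e)+C\Delta\le1+I-m+C\Delta.$$
Dividing by (9) proves (b). ∎

## 4. Proof of Theorem 1

Let $h_k=h_{\le RM^k}$ and $\chi_k=h_{\le M^k/R}$. Let $\Delta_k(z)$ be the variable $\Delta$ for the field $h(z+r_k\,\cdot)$, and put
$$\Delta_k^*(z)=\Delta_k(z)+\xi\operatorname{osc}_{B(z,20r_k)}\chi_k.$$
After rescaling, $h_{k+1}-\chi_k$ and $h_k-\chi_k$ become $\psi$ and $\psi^-$. So Proposition 5 holds **at level $k$**, in the following sense. It applies to segments of length in $[r_k,2r_k]$ that start within $10r_k$ of $z$. Euclidean distances are scaled by $r_k$, and $(\psi,\psi^-,\Delta)$ is replaced by $(h_{k+1},h_k,\Delta_k^*(z))$.

Say that a statement about $(n,z)$ holds **eventually** if, almost surely, for every bounded set $U$, it holds for all large $n$ and all $z\in r_n\mathbb Z^2\cap U$. By the Borel–Cantelli lemma, it suffices that the statement fail with probability $O(M^{-3n})$ for each fixed $z$.

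**Lemma 6.** *Eventually, $\sum_{k=0}^n\Delta_k^*(z)\le C\omega n$.*

*Proof.* The variable $\Delta_k(z)$ depends only on the band $(M^k/R,RM^{k+1}]$. Since $R^2\le M$, these variables are independent as $k$ ranges over one parity class. By Cauchy–Schwarz,
$$\mathbb E\exp\Big(ct\sum_{k\le n}\Delta_k(z)\Big)\le e^{CT(n+1)}.$$
Hence $\sum_{k\le n}\Delta_k(z)\le C\omega n$ eventually.

Next, write $\chi_k=\chi_0+\sum_{j<k}h_{(M^j/R,M^{j+1}/R]}$. The last term in the definition of $H$ gives
$$\xi\operatorname{osc}_{B(z,20r_k)}\chi_k\le Cr_k\sup_{B(z,20)}|\nabla\chi_0|+C\sum_{j<k}M^{j+1-k}\Delta_j(z).$$
Summing over $k$ completes the proof. ∎

**Lemma 7.** *Let $P$ be a continuous path whose endpoints $x,y$ satisfy $|x-y|\ge r$. Then $P$ can be cut into finitely many arcs, each of which has chord length in $[r,2r]$ and stays within $4r$ of its starting point.*

*Proof.* Let $x_0=x$. Let $x_{i+1}$ be the first point of $P$ after $x_i$ at distance $r$ from $x_i$. This sequence ends at a point at distance less than $r$ from $y$.

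Let $j$ be the last index with $|x_j-y|\ge r$, and cut at $x_1,\dots,x_j$. All later $x_i$ are within $r$ of $y$. So $|x_j-y|\le2r$, and the last arc lies in the closure of $B(x_j,r)\cup B(y,2r)$. ∎

Consider a finite tree of segments with levels $0,\dots,n$ and the following properties:

- Each level-$k$ segment $e$ has length in $[r_k,2r_k]$.
- For $k<n$, its children form a polygonal path $P_e$ with the same endpoints as $e$.
- All its descendants lie within $4r_k$ of its starting point.

Assign to each leaf a point $z\in r_n\mathbb Z^2$ nearest to its starting point. Its ancestor at level $k$ then starts within $5r_k$ of $z$.

For $e$ at level $k$, let $\Delta^*(e)$ be the minimum of $\Delta_k^*(z)$ over the leaves below $e$. Proposition 5 applies to $e$ with error $C\Delta^*(e)$. By Lemma 6, these errors sum to at most $C\omega n$ along every branch. This holds for all large $n$, simultaneously for all trees rooted in a given bounded set.

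**Lower bound on lengths.** Let $P$ be any left-right crossing of $[0,1]^2$. Apply Lemma 7 successively with $r=r_1,r_2,\dots,r_n$. The chords of the resulting arcs form such a tree, whose root $e_0$ is the chord of $P$. Proposition 5(a) gives
$$\ell_{h_{k+1}}(P_e)\ge e^{-m-C\Delta^*(e)}\ell_{h_k}(e).$$
Iterating from the root, and using the bound along each branch, we obtain
$$\sum_{\text{leaves }e}\ell_{h_n}(e)\ge e^{-mn-C\omega n}\,\ell_{h_0}(e_0).\tag{10}$$

**Upper bound on lengths.** Start from $e_0=[i/2,1+i/2]$. For each level-$k$ segment $e$, consider the polygons that meet the geometric requirements of Proposition 5(b). Choose $P_e$ among them to minimize $\ell_{h_{k+1}}$ up to a factor $e^\omega$.

All descendants of $e$ lie within $r_k/5$ of $e$, so we again obtain a tree as above. The same iteration gives
$$\sum_{\text{leaves }e}\ell_{h_n}(e)\le e^{-mn+C\omega n}\,\ell_{h_0}(e_0).\tag{11}$$
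The leaves form a path that contains a left-right crossing of $[0,1]^2$.

**Comparison with LFPP.** In law, $h_n-h^*_{r_n}$ and $r_n\nabla h_n$ are rescalings by $r_n$ of fixed smooth stationary Gaussian fields. By (4), their suprema on $B$ are almost surely $o(n)$ for fixed $\xi$.

So, at the cost of a factor $e^{o(n)}$, we may replace $h_n$ by $h^*_{r_n}$ in (10) and (11). At the same cost, the left side of (10) is at most the LFPP length of $P$, since each arc is at least as long as its chord.

Thus, almost surely for large $n$, the least LFPP crossing length at $\varepsilon=e^{-Tn}$ lies between $e^{-mn-C\omega n}$ and $e^{-mn+C\omega n}$. For large $n$ the same bounds hold for its median. By (1),
$$\lambda(\xi)T=m+O(\omega).\tag{12}$$
This is the first assertion of Theorem 1.

Finally, (2) gives $d_\gamma=2+2\lambda(\xi)+O(\gamma^2)$ and $\xi=\frac\gamma2(1+O(\gamma^{4/3}))$. Since $2^{-1/3}\kappa=c_*$, the second assertion follows. ∎

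## 5. Concentration of the LQG metric

From now on $\xi=\gamma/d_\gamma$, $D=D_h$ and $\lambda=\lambda(\xi)$. We use the following known facts [GM1, GM2, DFGPS].

- $D$ is a geodesic metric that induces the Euclidean topology.
- *Weyl scaling.* Almost surely, for all continuous $f$, the metric $D_{h+f}$ is obtained by weighting $D_h$-length by $e^{\xi f}$.
- For fixed $a\in\mathbb C\setminus\{0\}$ and $z\in\mathbb C$, almost surely $D_h(z+ax,z+ay)=|a|^{1-\lambda}D_{h(z+a\cdot)}(x,y)$ for all $x,y$.
- $\mathbb E\,D(0,1)^p<\infty$ for all real $p<4d_\gamma/\gamma^2$ [DFGPS, Theorems 1.8–1.11].

Let $S(x,y)$ be the average of $h$ over the segment $[x,y]$, and put
$$Y(x,y)=\log D(x,y)-(1-\lambda)\log|x-y|-\xi S(x,y).$$
This depends only on $h$ modulo constants, and it has the law of $Y:=Y(0,1)$. Multiply $D$ by a deterministic constant so that $\mathbb EY=0$. Define
$$X=\sup_{e=[x,y]\text{ standard}}\Big|\log\frac{D(x,y)}{\ell_{h_0}(e)}\Big|.$$

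**Proposition 8.** *The variable $X$ is small. Moreover, let $X^\rho$ be its conditional expectation given the frequencies in $(1/\rho,\rho]$. There is a universal $c>0$ such that, with $q=ct$,*
$$\|X-X^\rho\|_{L^q}\le C\xi\sqrt q\,\rho^{-1/4}\qquad\text{for all }\rho\ge R.$$

We first record a Gaussian inequality. Let $A$ be either $\mathbb R^2$ or $\{|p|\le1/\rho\}\cup\{|p|>\rho\}$. Expand the part of $h$ with frequencies in $A$ as $\sum_jg_jf_j$, modulo constants. Here the $g_j$ are independent standard Gaussians and $(f_j)$ is an orthonormal Cameron–Martin basis. We choose each $\hat f_j$ smooth and compactly supported in one component of $A\setminus\{0\}$, so that $f_j$ is bounded and continuous.

Suppose that an integrable functional $F$ is Lipschitz in any finitely many of the $g_j$, and that $\sum_j(\partial_jF)^2\le\Gamma^2$ almost surely. Then, for convex $\Psi\ge0$,
$$\mathbb E\,\Psi\big(F-\mathbb E[F\mid\text{frequencies outside }A]\big)\le\mathbb E\,\Psi(\pi\Gamma g/2),\tag{13}$$
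where $g$ is an independent standard Gaussian. For finitely many coordinates this is the Maurey–Pisier inequality [P, Theorem 2.2]. The general case follows by backward martingale convergence and Fatou's lemma.

Let $\mu$ be the normalized $D$-length measure on a geodesic from $x$ to $y$. Weyl scaling gives $D_{h+f}(x,y)\le D_h(x,y)\int e^{\xi f}d\mu$, with equality at $f=0$. So at points of differentiability,
$$\partial_j\log D(x,y)=\xi\int f_j\,d\mu.\tag{14}$$

*Proof of Proposition 8.* Since $t\ll\xi^{-2}$, the moment bound above shows that $K:=\log\mathbb Ee^{t|Y|}$ is finite. We will bound $K$ in terms of itself.

**Step 1: distortion of the metric.** For all $x\ne y$, define
$$Z(x,y)=\log\frac{D(x,y)}{|x-y|}-\xi S(0,1).$$
For fixed $x,y$, this equals $Y(x,y)-\lambda\log|x-y|+\xi(S(x,y)-S(0,1))$.

For $j\ge1$, let $\mathcal G_j=2^{-j}\mathbb Z^2\cap B(0,2^j)$. For distinct $x,y\in\mathcal G_j$, (3) gives $\operatorname{Var}(S(x,y)-S(0,1))\le Cj$. By Theorem 1, $t\xi^2+|\lambda|+1/t\le C\delta^{11}$. So Cauchy–Schwarz gives
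$$\mathbb Ee^{t|Z(x,y)|/2}\le e^{K/2+Ct\delta^{11}j}.$$
For a large universal $C_0$, set
$$\Theta_0=\sup_{j\ge1}\ \max_{x\ne y\in\mathcal G_j}\big(|Z(x,y)|-C_0\delta^{11}j\big)_+,\qquad\Theta=\Theta_0+\delta^{10}.$$
Summing over $j$ and over the at most $C2^{8j}$ pairs gives
$$\mathbb Ee^{t\Theta_0/2}\le2e^{K/2}.\tag{15}$$

We claim that, for all $x\ne y$ in $\mathbb C$,
$$|Z(x,y)|\le C\Theta+C\delta^{11}w,\qquad w=\log(3+|x|+|y|+|x-y|^{-1}).\tag{16}$$
Take $j=\lceil C(w+\Theta_0+\log\delta^{-1})\rceil$. For $i\ge j$, let $x_i,y_i$ be nearest points of $\mathcal G_i$ to $x,y$. Summing $D(x_i,x_{i+1})$ over $i\ge j$ gives
$$e^{-\xi S(0,1)}D(x,x_j)\le Ce^{\Theta_0}2^{-3j/4},$$
and the same holds for $y$. On the other hand,
$$e^{-\xi S(0,1)}D(x_j,y_j)\ge\tfrac12|x-y|e^{-\Theta_0}2^{-j/4}.$$
By the choice of $j$, it follows that $|Z(x,y)-Z(x_j,y_j)|\le\delta^{11}$. This proves (16).

**Step 2: regularity of geodesics.** Let $\eta:[0,1]\to\mathbb C$ be a constant-speed geodesic between the endpoints $x,y$ of a standard segment. For $s\ne s'$,
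$$\log\frac{|\eta(s)-\eta(s')|}{|s-s'|\,|x-y|}=Z(x,y)-Z(\eta(s),\eta(s')).$$
Apply (16) and absorb the term $C\delta^{11}\big|\log|\eta(s)-\eta(s')|\big|$ into the left side. Taking $s'=0$ first gives $\sup|\eta|\le Ce^{C\Theta}$. For general $s,s'$ we then get
$$\Big|\log\frac{|\eta(s)-\eta(s')|}{|s-s'|\,|x-y|}\Big|\le C\Theta+C\delta^{11}\log\frac1{|s-s'|}.\tag{17}$$

Now take $x=0$ and $y=1$. Let $\nu$ be Lebesgue measure on $[0,1]$, and put $U(z)=\int_0^1\log|z-s|\,ds$. The energy (3) of $\mu-\nu$ equals
$$\mathcal I=2\int_0^1\big[U(\eta(s))-U(s)\big]ds+\iint\log\frac{|s-s'|}{|\eta(s)-\eta(s')|}\,ds\,ds'.$$
The second term is at most $C\Theta$ by (17). If $\Theta\ge1$, so is the first, by the bound on $\sup|\eta|$.

If $\Theta<1$, then (17) gives $|\eta(s)|\le s+C\Theta$ and $|1-\eta(s)|\le1-s+C\Theta$. Hence $|\operatorname{Re}\eta(s)-s|\le C\Theta$ and $|\operatorname{Im}\eta(s)|\le C\sqrt\Theta$. The function $U$ is $\pi$-Lipschitz in the vertical direction and locally $\frac12$-Hölder on $\mathbb R$. So in both cases,
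$$\mathcal I\le C(\sqrt\Theta+\Theta)\le C(\delta^5+\delta^{-5}\Theta_0).$$

**Step 3: closing the estimate.** By (14) and Bessel's inequality, (13) applies to $Y$ with $A=\mathbb R^2$ and $\Gamma^2=C\xi^2(\delta^5+\delta^{-5}\Theta_0)$. Note that $t^2\xi^2\delta^5\asymp T$ and $t\xi^2\delta^{-5}\asymp\delta^6$. Jensen's inequality and (15) give
$$e^K\le2\,\mathbb Ee^{\pi^2t^2\Gamma^2/8}\le2e^{CT}\,\mathbb Ee^{C\delta^6t\Theta_0}\le2e^{CT}(2e^{K/2})^{C\delta^6}.$$
Since $K$ is finite, it follows that $K\le CT$. Thus $\Theta_0$ and each $|Y(x,y)|$ are small.

**Step 4: $X$ is small.** Fix a net segment $e=[x,y]$. By Hoeffding's lemma,
$$\Big|\log\frac{D(x,y)}{\ell_{h_0}(e)}\Big|\le|Y(x,y)|+|\lambda|+\xi\big|\text{average of }h_{(R,\infty)}\text{ over }e\big|+(\xi\operatorname{osc}_Bh_0)^2.$$
Every term on the right is small, by Step 3, (12) and (4)–(6).

Now pass from a net segment to a nearby standard segment. This changes $\log\ell_{h_0}$ by at most $CM^{-2}(1+\sup_B|\nabla h_0|)$, which is small. By (16) and the triangle inequality, it changes $\log D$ by at most $C/M$ if $\Theta_0\le1$. If $\Theta_0>1$, the change is at most $C\Theta_0$, again by (16). So $X$ is small.

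**Step 5: dependence on distant frequencies.** For a geodesic as in Step 2, (17) gives $\iint|z-z'|^{-1/2}d\mu\,d\mu\le Ce^{C\Theta}$. By the Fourier formula for the Riesz energy,
$$\int_{|p|>\rho}\frac{|\hat\mu|^2}{|p|^2}\,dp\le\rho^{-1/2}\int\frac{|\hat\mu|^2}{|p|^{3/2}}\,dp\le Ce^{C\Theta}\rho^{-1/2}.$$

The quantity $\log\ell_{h_0}(e)$ does not depend on frequencies above $\rho$. Its derivative in a low-frequency direction $f_j$ is $\xi\int f_j\,d\mu'$, for a probability measure $\mu'$ on $e$. Since $|\hat\mu-\hat\mu'|\le Ce^{C\Theta}|p|$,
$$\int_{|p|\le1/\rho}\frac{|\hat\mu-\hat\mu'|^2}{|p|^2}\,dp\le Ce^{C\Theta}\rho^{-2}.$$

These gradient bounds are uniform in $e$. They pass to $X$, which by continuity is a supremum over countably many segments. So (13) applies to $X$ with $A=\{|p|\le1/\rho\}\cup\{|p|>\rho\}$, $\Gamma=C\xi e^{C\Theta}\rho^{-1/4}$ and $\Psi(s)=|s|^q$. If $c$ is small enough, then (15) and $K\le CT$ give $\|e^{C\Theta}\|_{L^q}\le C$. ∎

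## 6. Proof of Theorem 2

Let $X_k(z)$ be the maximum of $X$ over the fields $h(z'+r_k\,\cdot)$, where $z'\in z+r_k\mathbb Z^2$ and $|z'-z|\le20r_{k-1}$. There are at most $CM^2$ such points, so $X_k(z)$ is small. By scaling,
$$\Big|\log\frac{D(x,y)}{r_k^{-\lambda}\ell_{h_k}([x,y])}\Big|\le X_k(z)\quad\text{whenever }|x-y|\in[r_k,2r_k]\text{ and }|x-z|\le10r_{k-1}.\tag{18}$$

**Lemma 9.** *Eventually, $\max_{k\le n+1}X_k(z)\le C\omega n$ and $\sum_{k=0}^{n+1}\min(X_k(z),T)\le C\omega n$.*

*Proof.* The first bound follows from smallness with $u=4n$.

For $i\ge1$, define $X_{k,i}$ in the same way as $X_k(z)$, but with $X^{M^i}$ in place of $X$. It depends only on the band $(M^{k-i},M^{k+i}]$. We have $(CM^2)^{1/q}\le2$, and $\xi\sqrt q\to0$ as $\xi\to0$. So Proposition 8 gives
$$\|X_k(z)-X_{k,i}\|_{L^q}\le\tfrac12M^{-i/4}.$$
For $i\ge2$, Markov's inequality shows that the event
$$E_{k,i}=\{|X_{k,i}-X_{k,i-1}|>M^{-i/16}\}$$
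has probability at most $M^{-iq/16}$.

Call $k$ *irregular* if some $E_{k,i}$ occurs. For every other $k$ we have $X_k(z)\le X_{k,1}+\omega$. The variables $X_{k,1}$ are small, and they are independent within each parity class. As in Lemma 6, their sum over $k\le n+1$ is eventually at most $C\omega n$.

Suppose that at least $b$ of the levels $0,\dots,n+1$ are irregular. By the finite Vitali covering lemma, there are disjoint intervals $(k-i,k+i]$ with $\sum6i\ge b$ whose events $E_{k,i}$ all occur. Events belonging to disjoint intervals are independent. Summing over all such families bounds the probability by
$$M^{-qb/192}\Big(1+\sum_{i\ge2}M^{-iq/32}\Big)^{n+2}\le2^{n+2}M^{-qb/192}.$$
So eventually at most $800n/q$ levels are irregular. They contribute at most $800nT/q\le C\omega n$ to the sum. ∎

We now work on the almost sure event of Lemmas 6 and 9. Take any geodesic with distinct endpoints. Use Lemma 7 to cut it into finitely many arcs at some level $k_0$. It suffices to treat one of these arcs, which we call the root.

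Cut the root successively at scales $r_{k_0+1},r_{k_0+2},\dots$. For an arc $\alpha$, let $e_\alpha$ be its chord, and let $P_\alpha$ be the polygon formed by the chords of its children.

Fix a large $n$, call the level-$n$ arcs leaves, and assign lattice points $z$ to the leaves as in Section 4. For $\alpha$ at level $k\le n$, let $\mathfrak e(\alpha)$ be the minimum of
$$\Delta_k^*(z)+X_k(z)+X_{k+1}(z)$$
over the leaves below $\alpha$. We have three facts.

**(i)** *Along every branch, $\sum\min(\mathfrak e(\alpha),T)\le C\omega n$. Also, $\mathfrak e(\alpha)\le C\omega n$ for every $\alpha$.*

This follows from Lemmas 6 and 9.

**(ii)** *If $k<n$, then $\big|\log(|P_\alpha|/|e_\alpha|)-m/3\big|\le C\delta^{-1/2}\mathfrak e(\alpha)$.*

Indeed, distances add along a geodesic. So (18) and (12) give
$$\log\frac{\ell_{h_{k+1}}(P_\alpha)}{\ell_{h_k}(e_\alpha)}\le-\lambda T+\mathfrak e(\alpha)\le-m+C\mathfrak e(\alpha).$$
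Comparing this with Proposition 5(a) at level $k$ proves (ii).

**(iii)** *At most $Ce^{C\mathfrak e(\alpha)}$ level-$k$ arcs start within $2r_k$ of the start of $\alpha$.*

To see this, let $z$ attain $\mathfrak e(\alpha)$, and take all extrema over $B(z,20r_k)$. By (18), each such arc has $D$-length at least $r_k^{1-\lambda}e^{\xi\min h_k-X_k(z)}$. The first and last of their starting points can be joined by at most $C$ segments to which (18) applies. So the geodesic between these two points has length at most $Cr_k^{1-\lambda}e^{\xi\max h_k+X_k(z)}$. It contains all of the arcs except the last. Finally, $\xi\operatorname{osc}h_k\le1+2\Delta_k^*(z)$, because $\xi H\le\delta\sqrt\Delta$.

**Lower bound on the dimension.** Give the root mass one. Split the mass of each arc among its children in proportion to their chord lengths. This defines a probability measure on the geodesic which does not depend on $n$.

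Since $|P_\alpha|\ge|e_\alpha|$, fact (ii) implies
$$\log\frac{|P_\alpha|}{|e_\alpha|}\ge\frac m3-C\delta^{-1/2}\min(\mathfrak e(\alpha),T).$$
By (i), for large $n$ every leaf has mass at most
$$r_n\exp(-mn/3+C\delta^{-1/2}\omega n).$$
By (i) and (iii), a ball of radius $r_n$ meets at most $Ce^{C\omega n}$ leaves. The mass distribution principle now gives
$$\dim_{\rm H}\ge1+\frac m{3T}-C\frac{\omega}{\sqrt\delta\,T}.\tag{19}$$

**Upper bound on the dimension.** Call an arc at a level $k<n$ *good* if $\mathfrak e(\alpha)\le T$, and *bad* otherwise. Descend randomly from the root as follows.

- From a good arc $\alpha$, move to a child $\alpha'$ with probability $|e_{\alpha'}|/|P_\alpha|$.
- From a bad arc at level $k$, choose $i\ge1$ with probability $2^{-i}$. Jump to a uniformly chosen level-$(k+i)$ descendant that is either good or a leaf. Stop if there is none.

The descendants at level $k+i$ start in a union of $CM^{2i}$ squares of side $r_{k+i}$. By (iii), there are at most $e^{CTi}$ candidates for a jump if $k+i<n$. By (i) and (iii), there are at most $e^{CTi+C\omega n}$ if $k+i=n$.

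Any given leaf is reached by following its branch and jumping over each maximal run of bad ancestors. By (i), it has at most $C\omega n/T$ bad ancestors. So the probabilities of all the jumps multiply to at least $e^{-C\omega n}$.

Apply (ii) and (i) to the remaining steps. For large $n$, every leaf is reached with probability at least
$$r_n\exp(-mn/3-C\delta^{-1/2}\omega n).$$
These probabilities sum to at most one, which bounds the number of leaves. Each leaf has diameter at most $8r_n$. Hence
$$\overline{\dim}_{\rm M}\le1+\frac m{3T}+C\frac{\omega}{\sqrt\delta\,T}.\tag{20}$$

Finally,
$$\frac m{3T}=\frac\kappa3\xi^{4/3}=\frac{c_*}6\gamma^{4/3}+O(\gamma^{8/3}),\qquad\frac\omega{\sqrt\delta\,T}=\kappa\,\xi^{4/3+1/36}.$$
Since $\dim_{\rm H}\le\overline{\dim}_{\rm M}$, the bounds (19) and (20) prove Theorem 2. ∎
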